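\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,mathrsfs}
\usepackage[left=3.5cm,right=3.5cm,top=3.5cm,bottom=2.75cm]{geometry}
\usepackage{enumitem}
\setenumerate{label={\rm (\alph{*})}}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\lebe}{\mathrm L}
\newcommand{\sobo}{\mathrm W}
\newcommand{\hold}{\mathrm C}
\newcommand{\bv}{\mathrm{BV}}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\haus}{\mathscr H^{n-1}}
\newcommand{\mres}{\mathbin{\llcorner}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spt}{spt}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
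\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Linear extension in $\sobo^{k,1}$]{One-sided kernels and\\ linear extension of $\sobo^{k,1}$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\R^n$ be open and $k\geq1$. We prove that if every function in $\sobo^{k,1}(\Omega)$ has an extension in $\sobo^{k,1}(\R^n)$, then there is a bounded \emph{linear} extension operator
$$
E\colon \sobo^{k,1}(\Omega)\to\sobo^{k,1}(\R^n).
$$
This settles, for all orders and dimensions, the case $p=1$ left open by Haj\l asz, Koskela and Tuominen. The proof combines a linear extension theorem in $\bv^k$ with one-sided integral formulas for traces.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\geq2$, be open and non-empty, let $k\geq1$ be an integer and let $1\leq p<\infty$. The extension problem for Sobolev functions concerns the restriction map
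\begin{equation}\label{eq:restr}
\sobo^{k,p}(\R^n)\to\sobo^{k,p}(\Omega),\qquad w\mapsto w|_\Omega .
\end{equation}
If this map is onto, the open mapping theorem gives a constant $C_\Omega$ such that every $u\in\sobo^{k,p}(\Omega)$ has an extension $\tilde u$ with
\begin{equation}\label{eq:nonlinear}
\|\tilde u\|_{\sobo^{k,p}(\R^n)}\leq C_\Omega\|u\|_{\sobo^{k,p}(\Omega)}.
\end{equation}
Nothing in this argument makes $\tilde u$ depend linearly on $u$. Yet linearity is what allows one to carry interpolation and duality results from $\R^n$ over to $\Omega$. It is therefore a basic question whether surjectivity of \eqref{eq:restr} already implies that there is a bounded linear right inverse.

For $1<p<\infty$, Haj\l asz, Koskela and Tuominen \cite{HKT} proved that this is so for every domain. Two facts lie behind their theorem:
\begin{enumerate}
\item Surjectivity of \eqref{eq:restr} forces the \emph{measure density condition}
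\begin{equation}\tag{D}\label{eq:D}
|\Omega\cap B(x,r)|\geq c_0r^n\qquad\text{for }x\in\overline\Omega,\ 0<r\leq1 .
\end{equation}
\item Under \eqref{eq:D}, an extension operator of Whitney type is bounded on the space of restrictions; see also Rychkov \cite{Rychkov} and Shvartsman \cite{Shvartsman}.
\end{enumerate}

The first fact remains true for $p=1$. The second one rests on the maximal theorem, and the case $p=1$ was left open in \cite{HKT}; see also \cite{GBR}. There is reason for doubt at this endpoint. By Peetre's theorem \cite{Peetre}, the trace operator $\sobo^{1,1}(\R^n_+)\to\lebe^1(\R^{n-1})$ is onto but has no bounded linear right inverse.

For $p=1$, linear extension operators have been constructed under geometric assumptions: on Lipschitz domains \cite{Stein}, where they can even preserve solenoidality \cite{GS}, on $(\varepsilon,\delta)$-domains \cite{Jones}, and, for $k=1$, on bounded simply connected extension domains in the plane \cite{KRZ}. For general domains and $k=1$, the extension property has been characterized by Burago--Maz'ya \cite{BM} in $\bv$ and by Garc\'ia-Bravo--Rajala \cite{GBR} in $\sobo^{1,1}$. Their extensions are built from level sets and are not linear.

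Our main result answers the question with no assumption on the geometry, the dimension or the order.

\begin{theorem}\label{thm:main}
Let $n\geq2$, $k\geq1$, and let $\Omega\subset\R^n$ be open. The following conditions are equivalent:
\begin{enumerate}
\item\label{it:onto} Every $u\in\sobo^{k,1}(\Omega)$ is the restriction of a function in $\sobo^{k,1}(\R^n)$.
\item\label{it:linear} There is a bounded linear operator $E\colon\sobo^{k,1}(\Omega)\to\sobo^{k,1}(\R^n)$ such that $Eu|_\Omega=u$ for all $u$.
\end{enumerate}
One can choose $E$ with norm bounded in terms of $n$, $k$ and the constant in \eqref{eq:nonlinear}.
\end{theorem}

We first construct a linear extension that is allowed to jump, and then remove the jumps. Let $\bv^k(\R^n)$ be the space of all $w\in\sobo^{k-1,1}(\R^n)$ for which $D^kw$ is a finite measure, normed by $\|w\|_{\sobo^{k-1,1}}+|D^kw|(\R^n)$. The first step only needs measure density.

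\begin{theorem}\label{thm:BV}
Let $\Omega\subset\R^n$ be open and satisfy \eqref{eq:D}. There is a linear operator $\mathsf P\colon\bv^k(\R^n)\to\bv^k(\R^n)$, of norm at most $c(n,k,c_0)$, such that $\mathsf Pw=w$ in $\Omega$ for all $w$, and $\mathsf Pw=0$ whenever $w=0$ in $\Omega$.
\end{theorem}

What replaces the maximal theorem here is the following statement on the lattice. For a finitely supported $g$ on $\Z^n$, let $\TV(g)$ be the sum of $|g(x)-g(y)|$ over all nearest-neighbour edges $\{x,y\}$.

\begin{theorem}\label{thm:lattice}
Let $V\subset\Z^n$ be finite and $b\colon V\to[0,\infty)$. For $f,g\in\R^V$, extended by zero, put
$$
J(g,f)\coloneqq\TV(g)+\sum_{x\in V}b(x)|g(x)-f(x)|.
$$
There is a linear map $L\colon\R^V\to\R^V$ such that $J(Lf,f)\leq c\,J(g,f)$ for all $f,g\in\R^V$. The constant $c$ depends on $n$ only.
\end{theorem}

For the second step we use the key idea of Gmeineder, Rai\c t\u a and Van Schaftingen \cite{GRVS}. They represent a function by a homogeneous kernel that vanishes on one side of a hyperplane. Homogeneity makes the $\lebe^1$-norm of this kernel in the boundary variable uniformly bounded, and $\lebe^1$-trace estimates follow. They then extend a function by lifting its trace, which by Peetre's theorem cannot be done linearly. We lift the \emph{kernel} instead. If a trace has the form $\int\kappa(y)\dif\mu(y)$ with $\kappa$ bounded in $\lebe^1$ of the boundary, and $s$ is a nonlinear lifting, then $\int s(\kappa(y))\dif\mu(y)$ lifts the trace and is linear in $\mu$. We only need their formula for the operator $D^k$, where it goes back to Sobolev and Smith \cite{Smith}.

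This removes the jump on one Lipschitz piece of $\partial\Omega$. In general there are infinitely many pieces, of infinite total area, and the supports of their kernels may overlap without bound. We deal with this by using the one-sided kernels a second time. They allow us to split off from $u$, in an absolutely summable way, one function for each piece that carries the trace on this piece up to a compact error (Proposition~\ref{prop:split}). The splitting is bounded in the norm of $\sobo^{k,1}(\Omega)$, and here hypothesis \ref{it:onto} is used beyond \eqref{eq:D}.

Section~\ref{sec:prel} collects the consequences of \eqref{eq:D} and the representation formulas. Theorem~\ref{thm:lattice} is proved in Section~\ref{sec:lattice}, Theorem~\ref{thm:BV} in Section~\ref{sec:BV}, and Theorem~\ref{thm:main} in Section~\ref{sec:main}. Section~\ref{sec:cons} records some consequences and returns to Peetre's theorem.

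\section{Measure density, traces and representation formulas}\label{sec:prel}

We write $\mathcal P$ for the polynomials of degree at most $k-1$, $\T$ for the symmetric $(k-1)$-tensors with their Euclidean norm (so $\T=\R$ if $k=1$), and
$$
\mathcal Z\coloneqq\{z\in\bv^k(\R^n)\colon z=0\text{ in }\Omega\}.
$$
Unless stated otherwise, $c$ denotes positive constants depending only on $n$, $k$, $c_0$ and $C_\Omega$.

\subsection{Measure density}
The first lemma is essentially contained in \cite{HKT}. For $p=1$ the proof is short and does not need connectedness.

\begin{lemma}\label{lem:density}
Suppose that every $u\in\sobo^{k,1}(\Omega)$ has an extension of norm at most $C_\Omega\|u\|_{\sobo^{k,1}(\Omega)}$ in $\bv^k(\R^n)$. Then \eqref{eq:D} holds with $c_0=c_0(n,k,C_\Omega)$.
\end{lemma}

\begin{proof}
By Sobolev's inequality, $\|D^{k-1}u\|_{\lebe^{n/(n-1)}(\Omega)}\leq c\|u\|_{\sobo^{k,1}(\Omega)}$. Assume that $0\in\overline\Omega$ and $r\leq1$. Put $r_i=r(2^{-1}+2^{-i-1})$ and $y_i=r^{-n}|\Omega\cap B(0,r_i)|$. Testing with $u=\eta x_1^{k-1}$, where $\eta$ is a cut-off between the radii $r_{i+1}$ and $r_i$, gives $y_{i+1}^{1-1/n}\leq c2^{ik}y_i$. If $y_0$ is below a constant $c_0(n,k,C_\Omega)$, this recursion implies $y_i\to0$. That is impossible, since $|\Omega\cap B(0,r/2)|>0$.
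\end{proof}

For the rest of this section we assume \eqref{eq:D}. By Lebesgue's density theorem, $|\partial\Omega|=0$.

Let $B$ be an open ball or cube of diameter $\ell$, and let $A\subset B$ satisfy $|A|\geq\theta|B|$. Denote by $\pi_A$ the $\lebe^2(A)$-orthogonal projection onto $\mathcal P$, which is defined on $\lebe^1(A)$. Every $\pi\in\mathcal P$ satisfies $\sup_B|\pi|\leq c_\theta|A|^{-1}\int_A|\pi|$, see \cite{BG}. Hence Poincar\'e's inequality takes the form
\begin{equation}\label{eq:poincare}
\sum_{j=0}^{k-1}\ell^{j-k}\int_B|D^j(w-\pi_Aw)|\dif x\leq c_\theta|D^kw|(B)\qquad\text{for }w\in\bv^k(\R^n).
\end{equation}

Singularities outside $\overline\Omega$ can be smoothed linearly, as was done for $k=1$ in \cite{GBR}.

\begin{lemma}\label{lem:smooth}
There is a bounded linear operator $\mathsf S$ on $\bv^k(\R^n)$ such that $\mathsf Sw=w$ in $\Omega$, $\mathsf Sw$ is smooth in $\R^n\setminus\overline\Omega$, and $D^k\mathsf Sw\mres\overline\Omega=D^kw\mres\overline\Omega$.
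\end{lemma}

\begin{proof}
Take the Whitney cubes $Q$ of $\R^n\setminus\overline\Omega$, subdivided so that their sides are at most $1$, and the usual partition of unity $\varphi_Q\in\hold_c^\infty(\frac98Q)$. Put $\mathsf Sw=w-\sum_Q\varphi_Q(w-\pi_Qw)$. By \eqref{eq:poincare}, the $\bv^k$-norms of the terms add up to at most $c|D^kw|(\R^n)$. Each term is supported away from $\overline\Omega$, and $\mathsf Sw=\sum_Q\varphi_Q\pi_Qw$ outside $\overline\Omega$.
\end{proof}

\subsection{The exposed part of the boundary}
We call a compact set $K\subset\partial\Omega$ \emph{exposed} if there are a unit vector $e$ and a neighbourhood $O$ of $K$ such that
\begin{equation}\label{eq:exposed}
(y-x)\cdot e\leq\tfrac14|y-x|\qquad\text{for }x\in K,\ y\in\overline\Omega\cap O .
\end{equation}
In coordinates with $e=e_n$, put $\gamma(y')=\min_{x\in K}(x_n+|y'-x'|/\sqrt{15})$. Then $K$ lies in the graph of the Lipschitz function $\gamma$, and $\overline\Omega\cap O$ lies on or below it. In particular, $\haus(K\cap B(y,t))\leq ct^{n-1}$ for all balls. Let $\nu$ be the upward unit normal of the graph.

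If $w\in\bv^k(\R^n)$, then $D^{k-1}w$ has approximate limits $\tr^\pm_Kw$ from the two sides $\pm\nu$ at $\haus$-a.e.\ point of $K$, and $D^kw\mres K=(\tr_K^+w-\tr_K^-w)\otimes\nu\,\haus\mres K$; see \cite[Thm.~3.77]{AFP}. A symmetric tensor of the form $\xi\otimes\nu$ is a multiple of $\nu^{\otimes k}$. Therefore
\begin{equation}\label{eq:jump}
D^kw\mres K=[w]\,\nu^{\otimes k}\,\haus\mres K,\qquad [w]\coloneqq\langle\tr_K^+w-\tr_K^-w,\nu^{\otimes(k-1)}\rangle .
\end{equation}
At points of $K$ where the graph has a tangent plane, $\Omega$ has density zero on the upper side, and hence positive lower density on the lower side by \eqref{eq:D}. Consequently,
\begin{equation}\label{eq:local}
\tr_K^-w=0\quad\text{if $w$ vanishes on the part of $\Omega$ in some neighbourhood of $K$.}
\end{equation}

\begin{lemma}\label{lem:Gamma}
There are at most countably many pairwise disjoint exposed sets $K_1,K_2,\dots$, with union $\Gamma$, such that
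$$
D^kz\mres\partial\Omega=[z]\,\nu^{\otimes k}\,\haus\mres\Gamma\qquad\text{for all }z\in\mathcal Z .
$$
\end{lemma}

\begin{proof}
Let $e$ range over a finite $\frac18$-net of the unit sphere and $m$ over the positive integers. Let $A_{e,m}$ be the set of all $x\in\partial\Omega$ such that $(y-x)\cdot e\leq\frac14|y-x|$ for all $y\in\overline\Omega\cap B(x,1/m)$. This set is closed, and its compact subsets of diameter less than $1/m$ are exposed. Exposed sets have finite $\haus$-measure. By inner regularity, $\bigcup_{e,m}A_{e,m}$ therefore agrees, up to an $\haus$-null set, with a countable disjoint union $\Gamma$ of exposed sets.

Let $z\in\mathcal Z$ and $\zeta=D^{k-1}z$. By \eqref{eq:D}, the approximate limit of $\zeta$ is zero at every point of $\partial\Omega$ where it exists. The Cantor part of $D\zeta$ vanishes on each level set of the approximate limit \cite[Prop.~3.92(c)]{AFP}, and $|\partial\Omega|=0$. So $D\zeta\mres\partial\Omega$ is absolutely continuous with respect to $\haus$ restricted to the jump points of $\zeta$ in $\partial\Omega$.

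At such a point $x$, one of the one-sided limits is not zero. Thus $\Omega$ has density zero at $x$ in some halfspace $\{(y-x)\cdot\theta>0\}$, $|\theta|=1$. By \eqref{eq:D}, it follows that $(y-x)\cdot\theta\leq\frac18|y-x|$ for all $y\in\overline\Omega$ close to $x$: otherwise the balls $B(y,\frac18|y-x|)$ would lie in this halfspace for some $y\in\overline\Omega$ arbitrarily close to $x$. Hence $x\in A_{e,m}$ for some $e$ and $m$, and the claim follows from \eqref{eq:jump}.
\end{proof}

\subsection{One-sided representation formulas}
Fix a unit vector $e$ and let $\Sigma=\{y\colon y\cdot e\geq\frac12|y|\}$. By \cite[Sec.~2.2]{GRVS}, for every $m\geq1$ there are kernels $\Phi_m^\pm$, smooth away from $0$, homogeneous of degree $m-n$ and supported in $\pm\Sigma$, such that
$$
\varphi(x)=\int_{\R^n}\Phi_m^\pm(y-x)\cdot D^m\varphi(y)\dif y\qquad\text{for }\varphi\in\hold_c^\infty(\R^n).
$$
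One may take $\Phi_m^\pm(y)=\frac{(-1)^m}{(m-1)!}\varrho(\pm y/|y|)\,|y|^{-n}y^{\otimes m}$, where $\varrho$ is a smooth probability density on the sphere supported in $\Sigma$.

Let $\eta\in\hold_c^\infty(B(0,2))$ satisfy $\eta=1$ on $B(0,1)$, and put
$$
\Phi^\pm_{m,\delta}\coloneqq\eta(\cdot/\delta)\Phi_m^\pm,\qquad \psi_m^\pm\coloneqq(-1)^m\operatorname{div}^m\big((1-\eta)\Phi_m^\pm\big).
$$
Since $(-1)^m\operatorname{div}^m\Phi_m^\pm$ is the Dirac mass, $\psi^\pm_m$ is a smooth function with integral $1$, supported in $(\pm\Sigma)\cap\{1\leq|y|\leq2\}$. For $w\in\bv^m(\R^n)$ and almost every $x$ we obtain
\begin{equation}\label{eq:repr}
\begin{gathered}
w(x)=A^\pm_{m,\delta}w(x)+\int\Phi^\pm_{m,\delta}(y-x)\cdot\mathrm dD^mw(y),\\
A^\pm_{m,\delta}w(x)\coloneqq\int\psi_m^\pm(y)\,w(x+\delta y)\dif y .
\end{gathered}
\end{equation}

Now let $K$ be exposed with direction $e$. We have
\begin{equation}\label{eq:cone}
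\dist(y,K)\geq\tfrac1{10}|y-x|
\end{equation}
if $x\in K$ and $y\in x+\Sigma$, and also if $x$ lies on or below the graph of $\gamma$ and $y\in x-\Sigma$. Indeed, in both cases $|y_n-\gamma(y')|\geq(\frac12-\frac1{\sqrt{15}})|y-x|\geq\frac15|y-x|$, while $|y_n-\gamma(y')|\leq2\dist(y,K)$. Put
$$
V^\pm_\delta\coloneqq\big(K\pm(\Sigma\cap\overline B(0,2\delta))\big)\setminus K .
$$
The next statement is the homogeneity argument of \cite[Prop.~3.1]{GRVS}, transferred to $K$. We will need the formula itself, and not only the trace inequality that it implies.

\begin{proposition}\label{prop:trace}
Let $K$ be exposed and $\delta>0$. The maps $y\mapsto\Phi^\pm_{1,\delta}(y-\cdot)|_K$ are continuous from $\R^n\setminus K$ to $\lebe^1(K,\R^n)$, with norms at most $c(n)$. For $w\in\bv^k(\R^n)$,
\begin{equation}\label{eq:traceformula}
\tr_K^\pm w=A^\pm_{1,\delta}D^{k-1}w+\int_{V_\delta^\pm}\Phi^\pm_{1,\delta}(y-\cdot)\cdot\mathrm dD^kw(y)\qquad\text{in }\lebe^1(K,\T).
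\end{equation}
The first term on the right defines a compact operator $\bv^k(\R^n)\to\lebe^1(K,\T)$.
\end{proposition}

\begin{proof}
Let $t=\dist(y,K)>0$. By \eqref{eq:cone}, the function $\Phi^\pm_{1,\delta}(y-\cdot)|_K$ vanishes outside $\overline B(y,10t)$. By homogeneity it is bounded by $ct^{1-n}$. This gives the norm bound. Continuity is clear, and compactness follows from the Arzel\`a--Ascoli theorem.

Let $\zeta=D^{k-1}w$ and $\delta'<\delta$. Subtracting two instances of \eqref{eq:repr} gives
$$
A^\pm_{1,\delta'}\zeta(x)-A^\pm_{1,\delta}\zeta(x)=\int(\Phi^\pm_{1,\delta}-\Phi^\pm_{1,\delta'})(y-x)\cdot\mathrm dD\zeta(y).
$$
Both sides are continuous, so this holds for every $x$. For $x\in K$, only $y\in V^\pm_\delta$ contribute. Let $\delta'\to0$. Since $\pm\Sigma\subset\{\pm y\cdot\nu\geq0\}$, we have $A^\pm_{1,\delta'}\zeta\to\tr^\pm_Kw$ a.e.\ on $K$. The contribution of $\Phi^\pm_{1,\delta'}$ has $\lebe^1(K)$-norm at most $c|D\zeta|(V^\pm_{\delta'})$, which tends to zero.
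\end{proof}

\section{Linear near-minimizers on the lattice}\label{sec:lattice}

Theorem~\ref{thm:lattice} is related to the $0$-extension problem of combinatorial optimization. We borrow two devices from that subject: the passage from partitions of small diameter to retractions \cite{CKR,LN}, and a minimax argument \cite{Moitra}. They are known to give constant factors for planar graphs \cite{EGKRTT}, whereas on general graphs the loss is unbounded. The point of this section is that no loss occurs on $\Z^n$, for any $n$.

In this section constants depend on $n$ only. For disjoint $A,B\subset\Z^n$, let $e(A,B)$ be the number of edges between $A$ and $B$, and let $\per A=e(A,\Z^n\setminus A)$. We write $|A|$ for the cardinality and $\alpha=1-\frac1n$. The Loomis--Whitney inequality gives $|A|^\alpha\leq\per A$ for finite $A$.

The first lemma selects a well connected piece by a minimality argument, in the spirit of David--Semmes \cite{DS}. Its last step is a version of Gustin's boxing inequality \cite{Gustin}.

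\begin{lemma}\label{lem:piece}
Let $R\subset\Z^n$ be finite and non-empty, and let $\mu$ be a finite measure on $R$ with $\mu(\{x\})\geq e(\{x\},\Z^n\setminus R)$ for all $x\in R$. Then there is a non-empty $S\subset R$ such that $e(S,R\setminus S)\leq\frac14\mu(S)$ and
\begin{equation}\label{eq:expander}
\mu(A)\leq c_1\,e(A,S\setminus A)\qquad\text{for }A\subset S,\ |A|\leq\tfrac12|S| .
\end{equation}
\end{lemma}

\begin{proof}
Call a non-empty set $S\subset R$ admissible if
$$
9\,e(S,R\setminus S)\leq\mu(S)+|S|^\alpha .
$$
The set $R$ is admissible. Since $|S|^\alpha\leq\per S\leq e(S,R\setminus S)+\mu(S)$, admissible sets satisfy $e(S,R\setminus S)\leq\frac14\mu(S)$. Choose an admissible $S$ of least $\ell^\infty$-diameter $D$, and among these one of least cardinality. If $D=0$, then \eqref{eq:expander} is trivial, so let $D\geq1$.

No proper subset of $S$ is admissible. Let $A\subset S$ with $0<|A|\leq\frac12|S|$, and let $B=S\setminus A$. We have $e(A,R\setminus A)+e(B,R\setminus B)=e(S,R\setminus S)+2e(A,B)$, and therefore
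$$
18\,e(A,B)\geq|A|^\alpha+|B|^\alpha-|S|^\alpha\geq(1-\alpha)|A|^\alpha .
$$
Here we used $|S|^\alpha-|B|^\alpha\leq\alpha|B|^{\alpha-1}|A|\leq\alpha|A|^\alpha$. Thus
\begin{equation}\label{eq:iso}
|A|^\alpha\leq18n\,e(A,S\setminus A)\qquad\text{for }A\subset S,\ |A|\leq\tfrac12|S| .
\end{equation}

Next let $Q$ be a lattice cube with $s$ points per side. If $s\leq D$, then $R\cap Q$ is not admissible, so $\mu(R\cap Q)\leq9\per Q=18ns^{n-1}$. Moreover, $S$ is covered by $2^n$ cubes with $D$ points per side. Hence, for every $s$,
\begin{equation}\label{eq:growth}
\mu(S\cap Q)\leq cs^{n-1}.
\end{equation}

Now fix $A$ as in \eqref{eq:expander} and $x\in A$. For integers $r\geq1$ put
$$
Q_r(x)=\{y\colon|y-x|_\infty<r\},\qquad a_r=|A\cap Q_r(x)|,\qquad b_r=e(A\cap Q_r(x),S\setminus A).
$$
A point outside $Q_r(x)$ has at most one neighbour inside. So \eqref{eq:iso}, applied to $A\cap Q_r(x)$, gives $a_r^\alpha\leq18n(b_r+a_{r+1}-a_r)$. Let $\theta=(36n2^n)^{-1}$, and suppose that $b_r\leq(\theta r)^{n-1}/(36n)$ for all $r$. Starting from $a_1=1$, we then get $a_r\geq(\theta r)^n$ by induction, because
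$$
a_{r+1}\geq(\theta r)^n+\frac{(\theta r)^{n-1}}{36n}=\theta^n(r^n+2^nr^{n-1})\geq\theta^n(r+1)^n .
$$
This is absurd, as $A$ is finite. Hence every $x\in A$ has a radius $r$ with $r^{n-1}\leq cb_r$. By Vitali's lemma, there are disjoint cubes $Q_{r_i}(x_i)$ of this kind such that the cubes $Q_{3r_i}(x_i)$ cover $A$. By \eqref{eq:growth},
$$
\mu(A)\leq c\sum_ir_i^{n-1}\leq c\sum_ie(A\cap Q_{r_i}(x_i),S\setminus A)\leq c\,e(A,S\setminus A).\qedhere
$$
\end{proof}

Let $Y$ be $\R^d$ with the $\ell^1$-norm $\|\cdot\|$. It is essential that the constants below do not depend on $d$.

\begin{lemma}\label{lem:partition}
Let $g\colon\Z^n\to Y$, and let $v(x)$ be the sum of $\|g(x)-g(y)\|$ over the neighbours $y$ of $x$. For every $\lambda>0$, every finite $R\subset\Z^n$ has a partition into sets $F$ such that
$$
\diam g(F)\leq c\lambda\qquad\text{and}\qquad\sum_F\per F\leq3\per R+\frac3\lambda\sum_{x\in R}v(x).
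$$
\end{lemma}

\begin{proof}
Define $\mu_R(\{x\})=e(\{x\},\Z^n\setminus R)+v(x)/\lambda$ for $x\in R$, so that the right-hand side equals $3\mu_R(R)$. We argue by induction on $|R|$. Let $R\neq\emptyset$, and let $S$ be given by Lemma~\ref{lem:piece} for $\mu=\mu_R$. Since $0<\per S\leq\frac54\mu(S)$, we have $\mu(S)>0$.

Let $m\in Y$ be a coordinatewise median of $g|_S$ with respect to counting measure. Apply \eqref{eq:expander} to the sets $\{g_i>t\}\cap S$ for $t>m_i$ and $\{g_i<t\}\cap S$ for $t<m_i$. Integrating in $t$ and summing over $i$, we obtain
$$
\int_S\|g-m\|\dif\mu\leq c_1\sum_{x\in S}v(x)\leq c_1\lambda\mu(S).
$$
Let $F_t=\{x\in S\colon\|g(x)-m\|\leq t\}$ and $t_0=8(c_1+1)\lambda$. Then $\mu(F_t)\geq\frac78\mu(S)$ for $t\geq t_0$. Also $\int_0^\infty e(F_t,S\setminus F_t)\dif t\leq\sum_{x\in S}v(x)\leq\lambda\mu(S)$. So for some $t\in[t_0,2t_0]$, the non-empty set $F=F_t$ satisfies $e(F,S\setminus F)\leq\frac18\mu(S)$. It follows that $\diam g(F)\leq4t_0$ and
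$$
e(F,R\setminus F)\leq\tfrac38\mu(S)\leq\tfrac12\mu(F).
$$
Hence $\per F\leq\frac32\mu(F)$. For $R'=R\setminus F$ we have
$$
\mu_{R'}(R')=\mu(R)-\mu(F)+e(F,R')\leq\mu(R)-\tfrac12\mu(F).
$$
Thus $\per F+3\mu_{R'}(R')\leq3\mu_R(R)$, and we conclude by applying the induction hypothesis to $R'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
Let $V'$ consist of $V$ and one further point of $\Z^n$, and let $\mathcal R$ be the finite set of maps $r\colon V\to V'$. For $f$ supported in $V$, put $f_r=f\circ r$ on $V$ and $f_r=0$ elsewhere. We define $\TV$ and $J$ for $Y$-valued maps by means of the norm of $Y$, so that they are sums over the coordinates. We claim that for all $Y$-valued $f,g$ supported in $V$,
\begin{equation}\label{eq:retraction}
\min_{r\in\mathcal R}J(f_r,f)\leq c_2J(g,f).
\end{equation}

Let $\phi(x)=\min_{y\in V'}\|g(x)-f(y)\|$. Then $\phi=0$ outside $V$, $\phi\leq\|g-f\|$, and $\TV(\phi)\leq\TV(g)$. By the coarea formula,
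$$
\int_1^2\sum_{j\in\Z}2^j\per\{\phi>\tau2^j\}\dif\tau=\TV(\phi).
$$
We can thus fix $\tau\in[1,2]$ such that the sets $R_j=\{\tau2^j<\phi\leq\tau2^{j+1}\}$ satisfy $\sum_j2^j\per R_j\leq2\TV(g)$. Partition each $R_j$ by Lemma~\ref{lem:partition} with $\lambda=2^j$. In each piece choose a point $x$, and let $r$ be constant on the piece, equal to a minimizer $y$ in the definition of $\phi(x)$. At points $x\in V$ with $\phi(x)=0$, choose $r(x)$ with $f(r(x))=g(x)$.

Then $\|f_r-g\|\leq c\phi$ everywhere, and so $\|f_r-f\|\leq c\|g-f\|$. Edges within one piece do not contribute to $\TV(f_r)$. Any other edge $\{x,y\}$ contributes at most $\|g(x)-g(y)\|+c\phi(x)+c\phi(y)$. Therefore
$$
\TV(f_r)\leq\TV(g)+c\sum_j2^j\sum_{F\subset R_j}\per F\leq c\TV(g),
$$
which proves \eqref{eq:retraction}.

To each pair $f,g\in\R^V$ associate the vector $(J(f_r,f)-c_2J(g,f))_{r\in\mathcal R}\in\R^{\mathcal R}$. Consider a convex combination of such vectors, with pairs $(f_i,g_i)$ and weights $t_i$. By \eqref{eq:retraction} for the maps $(t_if_i)_i$ and $(t_ig_i)_i$, it has a non-positive entry. So the convex hull of these vectors does not meet the open positive orthant. Separating the two sets, we find a probability vector $(p_r)$ with
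$$
\sum_rp_rJ(f_r,f)\leq c_2J(g,f)\qquad\text{for all }f,g\in\R^V .
$$
Since $J(\cdot,f)$ is convex, $Lf\coloneqq\sum_rp_rf_r$ has the required property.
\end{proof}

\section{Proof of the extension theorem in $\bv^k$}\label{sec:BV}

We deduce Theorem~\ref{thm:BV} from a local statement at finite resolution.

\begin{proposition}\label{prop:Ph}
Let $B$ be a unit ball, and let $G\supset\R^n\setminus\overline B$ be an open set with $|G\cap B(x,r)|\geq c_0r^n$ for all $x\in\overline G$ and $r>0$. For every sufficiently small $h\in2^{\Z}$ there is a linear map $P_h$, defined on the functions $w\in\bv^k(\R^n)$ that vanish outside $B$, such that $P_hw\in\hold_c^\infty(2B)$ depends only on $w|_G$ and
$$
\|D^kP_hw\|_{\lebe^1(\R^n)}+h^{-k}\|P_hw-w\|_{\lebe^1(G)}\leq c|D^kw|(\R^n).
$$
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:BV}]
In the situation of the proposition, the family $(P_hw)_h$ is bounded in $\sobo^{k,1}$ and relatively compact in $\lebe^1$. Let $P_Gw$ be its $\lebe^1$-limit along a fixed ultrafilter as $h\to0$. Then $P_G$ is linear, $P_Gw$ depends only on $w|_G$, and $P_Gw=w$ in $G$. By lower semicontinuity, $\|P_Gw\|_{\bv^k}\leq c\|w\|_{\bv^k}$.

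Take a partition of unity $\zeta_i\in\hold_c^\infty(B_i)$ on $\R^n$ with uniformly bounded derivatives, where the $B_i$ are unit balls of bounded overlap. By \eqref{eq:D}, the sets $G_i=\Omega\cup(\R^n\setminus\overline{B_i})$ satisfy the hypothesis of the proposition with a common constant. The operator $\mathsf Pw=\sum_iP_{G_i}(\zeta_iw)$ has the required properties.
\end{proof}

It remains to prove Proposition~\ref{prop:Ph}. On each Whitney cube we will recover the local polynomial of $w$ from $w|_G$, except possibly for one coefficient: the pure normal derivative of order $k-1$ at places where the boundary is nearly flat. This mirrors the trace theorem of \cite{GRVS}, in which this derivative is the only one without Besov regularity. The missing coefficient will be supplied by Theorem~\ref{thm:lattice}.

\subsection{A random walk on Whitney cubes}
Let $d=\dist(\cdot,G)$. Consider the half-open dyadic cubes $Q$ whose side $\ell_Q$ either equals $h$, or exceeds $h$ while $\dist(Q,G)\geq\diam Q$. Let $\mathcal W$ be the family of the maximal ones. These cubes tile $\R^n$, and
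\begin{equation}\label{eq:whitney}
\ell_Q\leq\max\{h,d(x)\}\leq4\sqrt n\,\ell_Q\qquad\text{for }x\in Q\in\mathcal W .
\end{equation}
We write $x_Q$ for the centre of $Q$, $Q^*$ for the open cube $\frac98Q$, and $Q\sim Q'$ if the closures meet, which includes $Q=Q'$. If $Q\sim Q'$, then $\ell_{Q'}\leq4\ell_Q$, and $Q^*$ meets only cubes $Q'\sim Q$.

Given a number $N\geq2$, we call $Q$ \emph{terminal} if $\ell_Q\leq Nh$. Only finitely many cubes are not terminal. The following construction is related to the Cantor subsets of the accessible boundary used for Hardy inequalities in \cite{KL,Azzam}.

\begin{lemma}\label{lem:walk}
One can choose $N=N(n,c_0)$ and, for each non-terminal $Q$, a probability distribution $M(Q,\cdot)$ on $\mathcal W$, with the following properties.
\begin{enumerate}
\item\label{it:step} If $M(Q,Q')>0$, then $\ell_{Q'}\leq\frac12\ell_Q$, and $Q$ is joined to $Q'$ by a chain of at most $c$ successively adjacent cubes.
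\item\label{it:contr} For every $Q'$, $\sum_Q\ell_Q^{n-2}M(Q,Q')\leq\frac12\ell_{Q'}^{n-2}$.
\item\label{it:nondeg} Run the Markov chain $M$ from $Q$ until it reaches a terminal cube, and let $\omega_Q$ be the law of the centre of that cube. Then $\spt\omega_Q\subset B(x_Q,c\ell_Q)$. If $Q$ is not terminal and $a,a'$ are affine functions with orthonormal gradients, then
$$
\int(|a|+|a'|)\dif\omega_Q\geq\frac{\ell_Q}{2N}.
$$
\end{enumerate}
\end{lemma}

For terminal $Q$, the measure $\omega_Q$ is the Dirac mass at $x_Q$.

\begin{proof}
In this proof, $c$ does not depend on $N$. Let $Q$ be non-terminal. Then $\ell_Q\leq d(x_Q)\leq4\sqrt n\ell_Q$. By the density hypothesis and polar coordinates, the set of directions in which the ray from $x_Q$ meets $G$ within distance $5\sqrt n\ell_Q$ has measure at least $1/c$. Choose one of these directions uniformly at random. Let $y$ be the first point of the ray with $d(y)=\ell_Q/N$, and let $M(Q,\cdot)$ be the law of the cube $Q'$ containing $y$.

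Since $\ell_Q/N>h$, \eqref{eq:whitney} gives $\ell_{Q'}\leq\ell_Q/N\leq4\sqrt n\ell_{Q'}$. The segment from $x_Q$ to $y$ meets only cubes of side at least $\ell_Q/(cN)$. This proves \ref{it:step}, with a length of the chain depending on $N$.

As $|y-x_Q|\geq\frac12\ell_Q$, we have $M(Q,Q')\leq cN^{1-n}$. For fixed $Q'$, the cubes $Q$ with $M(Q,Q')>0$ have side comparable to $N\ell_{Q'}$ and lie within distance $cN\ell_{Q'}$ of $Q'$. There are at most $c$ of them. So the sum in \ref{it:contr} is at most $cN^{-1}\ell_{Q'}^{n-2}$.

The sides decrease geometrically along the chain, which gives $\spt\omega_Q\subset B(x_Q,c\ell_Q)$. Suppose that the chain from $Q$ ends in the set $\{|a|+|a'|\leq\ell_Q/N\}$. Then its first step $Q'$ lies in $\{|a|+|a'|\leq c\ell_Q/N\}\cap B(x_Q,c\ell_Q)$. This set has volume at most $cN^{-2}\ell_Q^n$, which leaves at most $cN^{n-2}$ possibilities for $Q'$. The event therefore has probability at most $c/N$. Both \ref{it:contr} and \ref{it:nondeg} follow for large $N$.
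\end{proof}

\subsection{Recovering the local polynomials}
From now on $N$ is fixed. For $\pi\in\mathcal P$, $x\in\R^n$ and $\ell>0$ put
$$
\|\pi\|_Q\coloneqq\ell_Q^{1-k}\sup_Q|\pi|,\qquad|\pi|_{x,\ell}\coloneqq\sum_{j=0}^{k-2}\ell^{j+1-k}|D^j\pi(x)|.
$$
If $|x-x_Q|\leq c\ell_Q$, then $\|\pi\|_Q$ is comparable to $|\pi|_{x,\ell_Q}+|D^{k-1}\pi|$. The absence of the top order term has the consequence that
\begin{equation}\label{eq:gain}
|\pi|_{x,\ell}\leq\frac{\ell'}{\ell}|\pi|_{x,\ell'}\qquad\text{for }\ell'\leq\ell .
\end{equation}

Let $w\in\bv^k(\R^n)$ vanish outside $B$. If $Q$ is not terminal, let $w_Q=\pi_Qw$. If $Q$ is terminal, let $w_Q=\pi_{G\cap B_Q}w$, where $B_Q$ is a ball of radius $\ell_Q$ centred at a point of $\overline G$ nearest to $x_Q$. Thus $w_Q$ depends only on $w|_G$ when $Q$ is terminal.

We call a family $(t_Q)_{Q\in\mathcal W}$ of non-negative numbers \emph{controlled} if
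$$
\sum_Q\ell_Q^{n-1}t_Q\leq c|D^kw|(\R^n).
$$
This property persists if $t_Q$ is replaced by the sum over all cubes joined to $Q$ by a chain of bounded length. Apply \eqref{eq:poincare} on $Q^*$ if $Q$ is not terminal, and on a ball of radius $ch$ containing $Q^*\cup B_Q$ otherwise. These sets have bounded overlap. Moreover, for $Q\sim Q'$ the set $Q^*\cap Q'^*$ contains a cube of side comparable to $\ell_Q$. Therefore the families
\begin{equation}\label{eq:controlled}
\ell_Q^{1-n-k}\int_{Q^*}|w-w_Q|\dif x\qquad\text{and}\qquad\sum_{Q'\sim Q}\|w_Q-w_{Q'}\|_Q
\end{equation}
are controlled.

\begin{lemma}\label{lem:recover}
For each $Q\in\mathcal W$ there are a number $\beta_Q\in[0,c]$ and a linear map $\Pi_Q\colon\T\to\mathcal P$, both independent of $w$, and a polynomial $\hat w_Q\in\mathcal P$ depending linearly on $w|_G$, such that:
\begin{enumerate}
\item\label{it:term} If $Q$ is terminal, then $\hat w_Q=w_Q$ and $\Pi_Q=0$.
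\item\label{it:Pi} $\|\Pi_Q\xi\|_Q\leq c|\xi|$, and $\|\Pi_Q\xi-\Pi_{Q'}\xi\|_Q\leq c(\beta_Q+\beta_{Q'})|\xi|$ for $Q\sim Q'$.
\item\label{it:err} With $\rho_Q=\hat w_Q-w_Q$, the family $\|\rho_Q-\Pi_QD^{k-1}\rho_Q\|_Q+\beta_Q|D^{k-1}\rho_Q|$ is controlled.
\end{enumerate}
\end{lemma}

\begin{proof}
For terminal cubes we use \ref{it:term} as the definition and put $\beta_Q=1$. The second inequality in \ref{it:Pi} then follows from the first one whenever $Q$ or $Q'$ is terminal. If $k=1$, it suffices to take $\beta_Q=0$, $\Pi_Q=\mathrm{Id}$ and $\hat w_Q=0$ for the remaining cubes. So let $k\geq2$.

\emph{Step 1: a Hardy inequality.} If $x$ is the centre of a terminal cube $T$, write $w_x=w_T$. Put
$$
H_Q\coloneqq\int|w_Q-w_x|_{x,\ell_Q}\dif\omega_Q(x).
$$
This vanishes for terminal cubes. For the others, $\omega_Q=\sum_{Q'}M(Q,Q')\omega_{Q'}$ and \eqref{eq:gain} give
$$
H_Q\leq c\sum_{Q'}M(Q,Q')\|w_Q-w_{Q'}\|_Q+\sum_{Q'}M(Q,Q')\frac{\ell_{Q'}}{\ell_Q}H_{Q'} .
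$$
The first term is controlled, by \eqref{eq:controlled} and Lemma~\ref{lem:walk}\ref{it:step}. Multiply by $\ell_Q^{n-1}$ and sum over the finitely many non-terminal cubes. By Lemma~\ref{lem:walk}\ref{it:contr}, the second term can be absorbed. Hence $(H_Q)$ is controlled.

\emph{Step 2: definition of $\hat w_Q$.} Let $Q$ be non-terminal, and put
$$
\omega_Q^*\coloneqq\sum_{Q'\sim Q}\omega_{Q'},\qquad p_Q(\pi)\coloneqq\int|\pi|_{x,\ell_Q}\dif\omega_Q^*(x).
$$
Consider the fields of $(k-2)$-jets on the finite set $\spt\omega_Q^*$, normed by the same integral. The jets of polynomials in $\mathcal P$ form a subspace of dimension at most $\dim\mathcal P$. By Auerbach's lemma, there is a projection onto it of norm at most $\dim\mathcal P$. Apply this projection to the field $x\mapsto(D^jw_x(x))_{j\leq k-2}$, and let $\hat w_Q$ be a polynomial with the resulting jets, chosen linearly. Then $\hat w_Q$ depends only on $w|_G$, and
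$$
p_Q(\rho_Q)\leq c\int|w_Q-w_x|_{x,\ell_Q}\dif\omega^*_Q(x)\leq c\sum_{Q'\sim Q}\big(\|w_Q-w_{Q'}\|_Q+H_{Q'}\big).
$$
So the numbers $p_Q(\rho_Q)$ form a controlled family.

\emph{Step 3: definition of $\beta_Q$ and $\Pi_Q$.} Let $\beta_Q$ be the minimum of $\ell_Q^{-1}\int|a|\dif\omega_Q^*$ over all affine functions $a$ with $|\nabla a|=1$. Let $a_Q$ be a minimizer and $\nu_Q=\nabla a_Q$. Clearly $\beta_Q\leq c$, and hence $|a_Q|\leq c\ell_Q$ on $Q\cup\spt\omega_Q^*$. Put
$$
\Pi_Q\xi\coloneqq\langle\xi,\nu_Q^{\otimes(k-1)}\rangle\,\frac{a_Q^{k-1}}{(k-1)!}.
$$
This does not change if $a_Q$ is replaced by $-a_Q$. Since every derivative of $a_Q^{k-1}$ of order at most $k-2$ contains a factor $a_Q$,
\begin{equation}\label{eq:Pibound}
\|\Pi_Q\xi\|_Q\leq c|\xi|\qquad\text{and}\qquad p_Q(\Pi_Q\xi)\leq c\beta_Q|\xi| .
\end{equation}

Let $a$ be affine, and let $\nabla^\tau a$ be the component of $\nabla a$ orthogonal to $\nu_Q$. If $\nabla^\tau a\neq0$, we can write $a=(\nabla a\cdot\nu_Q)a_Q+|\nabla^\tau a|\,a'$, where $a_Q$ and $a'$ have orthonormal gradients. Lemma~\ref{lem:walk}\ref{it:nondeg} then yields
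\begin{equation}\label{eq:tangential}
|\nabla^\tau a|\leq\frac c{\ell_Q}\int|a|\dif\omega_Q+c\beta_Q|\nabla a| .
\end{equation}

Let $Q'\sim Q$ be non-terminal as well. Since $\omega_Q\leq\omega^*_{Q'}$, we have $\int|a_{Q'}|\dif\omega_Q\leq c\ell_Q\beta_{Q'}$. Choose the sign of $a_{Q'}$ so that $\nu_Q\cdot\nu_{Q'}\geq0$. Then \eqref{eq:tangential} gives $|\nu_Q-\nu_{Q'}|\leq c(\beta_Q+\beta_{Q'})$. Also $\int|a_Q-a_{Q'}|\dif\omega_Q\leq c\ell_Q(\beta_Q+\beta_{Q'})$. Together these imply $\sup_Q|a_Q-a_{Q'}|\leq c\ell_Q(\beta_Q+\beta_{Q'})$, and \ref{it:Pi} follows.

\emph{Step 4: proof of \ref{it:err}.} By Step 2, it suffices to show that
\begin{equation}\label{eq:coercive}
\|\pi-\Pi_QD^{k-1}\pi\|_Q+\beta_Q|D^{k-1}\pi|\leq c\,p_Q(\pi)\qquad\text{for }\pi\in\mathcal P .
\end{equation}
Each partial derivative $a$ of $\pi$ of order $k-2$ is affine, and
$$
\beta_Q|\nabla a|\leq\frac1{\ell_Q}\int|a|\dif\omega_Q^*\leq p_Q(\pi).
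$$
This bounds the second term in \eqref{eq:coercive}. By \eqref{eq:tangential}, it also gives $|\nabla^\tau a|\leq c\,p_Q(\pi)$. So, in an orthonormal frame containing $\nu_Q$, all components of the symmetric tensor $D^{k-1}\pi$ other than the purely normal one are bounded by $c\,p_Q(\pi)$. For $\pi'=\pi-\Pi_QD^{k-1}\pi$ this means that $|D^{k-1}\pi'|\leq c\,p_Q(\pi)$. By \eqref{eq:Pibound}, also $p_Q(\pi')\leq c\,p_Q(\pi)$. Since $\|\pi'\|_Q\leq c(p_Q(\pi')+|D^{k-1}\pi'|)$, we obtain \eqref{eq:coercive}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Ph}]
Put $f_Q=D^{k-1}\hat w_Q$ and $g_Q=D^{k-1}w_Q$. Both vanish unless $Q$ is within distance $ch$ of $B$. Identify the dyadic cubes of side $h$ with the points of $\Z^n$, and regard $f$ and $g$ as lattice functions that are constant on each $Q\in\mathcal W$. Let $V$ consist of the points belonging to cubes $Q$ that meet $2B$, and let $b=\beta_Qh/\ell_Q$ on $Q$. By \eqref{eq:controlled} and Lemma~\ref{lem:recover}\ref{it:err}, each component satisfies
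$$
h^{n-1}J(g,f)\leq c\sum_Q\ell_Q^{n-1}\Big(\sum_{Q'\sim Q}|g_Q-g_{Q'}|+\beta_Q|g_Q-f_Q|\Big)\leq c|D^kw|(\R^n).
$$
Let $L$ be given by Theorem~\ref{thm:lattice}; it does not depend on $w$. Apply $L$ to each component of $f$, and let $\bar f_Q\in\T$ be the mean of $Lf$ over $Q$. By Jensen's inequality, $\beta_Q|\bar f_Q-f_Q|$ is controlled. By Poincar\'e's inequality on the cubes $Q^*$, applied to the step function $Lf$, so is $\sum_{Q'\sim Q}|\bar f_Q-\bar f_{Q'}|$. With $\xi_Q=\bar f_Q-g_Q$, we conclude that
\begin{equation}\label{eq:xi}
\beta_Q|\xi_Q|+\sum_{Q'\sim Q}|\xi_Q-\xi_{Q'}|\quad\text{is controlled.}
\end{equation}

Now define
$$
v_Q\coloneqq\hat w_Q+\Pi_Q(\bar f_Q-f_Q).
$$
This polynomial depends linearly on $w|_G$, and it equals $w_Q$ if $Q$ is terminal. We have
$$
v_Q=w_Q+(\rho_Q-\Pi_QD^{k-1}\rho_Q)+\Pi_Q\xi_Q ,
$$
and for $Q\sim Q'$, by Lemma~\ref{lem:recover}\ref{it:Pi},
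$$
\|\Pi_Q\xi_Q-\Pi_{Q'}\xi_{Q'}\|_Q\leq c\big(|\xi_Q-\xi_{Q'}|+\beta_Q|\xi_Q|+\beta_{Q'}|\xi_{Q'}|\big).
$$
By \eqref{eq:controlled}, Lemma~\ref{lem:recover}\ref{it:err} and \eqref{eq:xi}, the family $\sum_{Q'\sim Q}\|v_Q-v_{Q'}\|_Q$ is therefore controlled.

Let $\varphi_Q\in\hold_c^\infty(Q^*)$ be a partition of unity with $|D^j\varphi_Q|\leq c\ell_Q^{-j}$ for $j\leq k$, and put $P_hw=\sum_Q\varphi_Qv_Q$. For small $h$, this function is supported in $2B$. On $Q$ we have $D^kP_hw=\sum_{Q'\sim Q}D^k(\varphi_{Q'}(v_{Q'}-v_Q))$, so
$$
\|D^kP_hw\|_{\lebe^1(\R^n)}\leq c\sum_Q\ell_Q^{n-1}\sum_{Q'\sim Q}\|v_Q-v_{Q'}\|_Q\leq c|D^kw|(\R^n).
$$
Finally, if $Q^*$ meets $G$, then $\ell_Q=h$ and $v_Q=w_Q$. The estimate for $\|P_hw-w\|_{\lebe^1(G)}$ thus follows from \eqref{eq:controlled}.
\end{proof}

\section{Proof of the extension theorem in $\sobo^{k,1}$}\label{sec:main}

In Theorem~\ref{thm:main}, \ref{it:linear} trivially implies \ref{it:onto}. Throughout this section we assume \ref{it:onto}, and we write
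$$
X\coloneqq\sobo^{k,1}(\Omega),\qquad\|u\|\coloneqq\sum_{|\alpha|\leq k}\|\partial^\alpha u\|_{\lebe^1(\Omega)}.
$$
By Lemma~\ref{lem:density}, \eqref{eq:D} holds. With $\mathsf P$ from Theorem~\ref{thm:BV}, put $E_0u\coloneqq\mathsf P\tilde u$, where $\tilde u\in\sobo^{k,1}(\R^n)$ is any extension of $u$. This does not depend on the choice of $\tilde u$. Hence $E_0\colon X\to\bv^k(\R^n)$ is a linear extension operator, and it is bounded by \eqref{eq:nonlinear}.

Let $\Gamma=\bigcup_jK_j$ be as in Lemma~\ref{lem:Gamma}. Our task is to find a bounded linear map $\Lambda\colon X\to\mathcal Z$ with
\begin{equation}\label{eq:goal}
[\Lambda u]=[E_0u]\quad\text{on }\Gamma .
\end{equation}

\subsection{Lifting jumps}

\begin{lemma}\label{lem:range}
There is a Borel set $\Gamma_0\subset\Gamma$ such that $\{[z]\colon z\in\mathcal Z\}=\lebe^1(\Gamma_0)$. Moreover, there is a continuous map $s\colon\lebe^1(\Gamma_0)\to\mathcal Z$ with $[s(g)]=g$ and $\|s(g)\|_{\bv^k}\leq c\|g\|_{\lebe^1}$.
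\end{lemma}

\begin{proof}
Let $z\in\mathcal Z$ and $0<\delta<\frac13$. Let $\chi_\delta$ be a smooth function that equals $1$ within distance $\delta$ of $\partial\Omega$, vanishes at distance at least $2\delta$, and satisfies $|D^j\chi_\delta|\leq c\delta^{-j}$ for $j\leq k$. Cover $\{\chi_\delta\neq0\}$ by balls of radius $3\delta$ centred on $\partial\Omega$, with bounded overlap. On each of these balls $B$ we may use \eqref{eq:poincare} with $A=\Omega\cap B$, for which $\pi_Az=0$. This gives
$$
\|\chi_\delta z\|_{\bv^k}\leq c|D^kz|(\{\dist(\cdot,\partial\Omega)<3\delta\}).
$$
As $\delta\to0$, the right-hand side tends to $c|D^kz|(\partial\Omega)=c\|[z]\|_{\lebe^1(\Gamma)}$, by Lemma~\ref{lem:Gamma}. Since $[\chi_\delta z]=[z]$, every $g$ in the range of the map $z\mapsto[z]$ has a preimage of norm at most $c\|g\|_{\lebe^1}$. In particular, the range is closed.

We have $[\varphi z]=\varphi[z]$ for $\varphi\in\hold_c^\infty(\R^n)$. Being closed, the range is therefore invariant under multiplication by all bounded Borel functions. As $\haus\mres\Gamma$ is $\sigma$-finite, such a subspace has the form $\lebe^1(\Gamma_0)$.

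The map $s$ is provided by the Bartle--Graves theorem in the form of \cite[Prop.~7.2]{Michael}: if a bounded linear map between Banach spaces is onto and each $g$ has a preimage of norm at most $c\|g\|$, then it has a continuous right inverse $s$ with $\|s(g)\|\leq2c\|g\|$.
\end{proof}

The map $s$ is not linear in general. Two classes of operators can nevertheless be lifted linearly. The first part of the next lemma is in the spirit of the Lewis--Stegall factorization of representable operators through $\ell^1$ \cite{LS}.

\begin{lemma}\label{lem:lift}
\begin{enumerate}
\item\label{it:kernel} Let $O\subset\R^n$ be open, and let $\kappa\colon O\to\lebe^1(\Gamma_0)$ be continuous and bounded. There is a linear map $\Lambda$ from the finite signed measures on $O$ to $\mathcal Z$ with
$$
[\Lambda\mu]=\int_O\kappa\dif\mu,\qquad\|\Lambda\mu\|_{\bv^k}\leq c\sup_O\|\kappa\|_{\lebe^1}\,|\mu|(O).
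$$
\item\label{it:compact} Let $C\colon X\to\lebe^1(\Gamma_0)$ be a compact linear operator and $\varepsilon>0$. There is a linear map $\Lambda\colon X\to\mathcal Z$ with
$$
[\Lambda u]=Cu,\qquad\|\Lambda u\|_{\bv^k}\leq c\big(\|Cu\|_{\lebe^1}+\varepsilon\|u\|\big).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
For \ref{it:kernel}, take the Bochner integral $\Lambda\mu=\int_Os(\kappa(y))\dif\mu(y)$.

For \ref{it:compact}, consider the averaging projections $\mathbb E$ onto spans of finitely many indicators of disjoint sets of finite positive measure. They have norm $1$, and on any compact subset of $\lebe^1(\Gamma_0)$ a suitable one is uniformly close to the identity. Put $C_0=C$ and $C_{i+1}=C_i-\mathbb E_iC_i$, where $\mathbb E_i$ is chosen so that $\|C_{i+1}\|\leq2^{-i-1}\varepsilon$. Then $C=\sum_{i\geq0}\mathbb E_iC_i$. Let $s_i$ be the linear map on the range of $\mathbb E_i$ that agrees with $s$ on the spanning indicators. These have disjoint supports, so $\|s_i\|\leq c$. We take $\Lambda=\sum_{i\geq0}s_i\mathbb E_iC_i$.
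\end{proof}

\subsection{Splitting off the traces}
For an exposed set $K$ and $u\in X$, put $\tr_Ku\coloneqq\tr_K^-E_0u$. By Proposition~\ref{prop:trace}, this is a bounded operator $X\to\lebe^1(K,\T)$. By \eqref{eq:local}, if $u$ agrees near $K$ with a function $f\in\hold^\infty(\R^n)$, then $\tr_Ku=D^{k-1}f|_K$.

Multiplication by a cut-off function near $K$ produces commutator terms that are not small. The one-sided formula \eqref{eq:repr} gives a substitute for which they are small.

\begin{lemma}\label{lem:localize}
Let $K$ be exposed, $O\supset K$ open, and $\varepsilon>0$. There are $\chi\in\hold_c^\infty(O,[0,1])$ and a bounded linear operator $R\colon X\to X$ such that:
\begin{enumerate}
\item\label{it:supp} $Ru=0$ outside $\spt\chi$.
\item\label{it:almost} $\sum_{|\alpha|\leq k}\|\partial^\alpha Ru-\chi\partial^\alpha u\|_{\lebe^1(\Omega)}\leq\varepsilon\|u\|$.
\item\label{it:comp} The operator $u\mapsto\tr_K(u-Ru)$ is compact.
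\end{enumerate}
\end{lemma}

\begin{proof}
Let $d_K=\dist(\cdot,K)$. Choose smooth functions $0\leq\chi_\delta\leq1$ with $\chi_\delta=1$ on $\{d_K\leq\delta\}$, $\chi_\delta=0$ on $\{d_K\geq2\delta\}$, and $|D^j\chi_\delta|\leq c\delta^{-j}$ for $j\leq k$. We only consider $\delta\leq1$ so small that $\{d_K\leq2\delta\}\subset O$ and that $\Omega\cap\{d_K\leq2\delta\}$ lies below the graph associated with $K$. With $w=E_0u$ and $A_\delta=A^-_{k,\delta}$, put
$$
R_\delta u\coloneqq\chi_\delta(w-A_\delta w)|_\Omega .
$$

Let $|\alpha|=k$. In $\Omega$ we have
\begin{equation}\label{eq:leibniz}
\partial^\alpha R_\delta u-\chi_\delta\partial^\alpha u=-\chi_\delta\partial^\alpha A_\delta w+\sum_{\beta<\alpha}\binom\alpha\beta\partial^{\alpha-\beta}\chi_\delta\;\partial^\beta(w-A_\delta w).
\end{equation}
By \eqref{eq:repr}, for $|\beta|\leq k-1$,
\begin{align*}
\partial^\alpha A_\delta w(x)&=\delta^{-n}\int\psi_k^-\Big(\frac{y-x}\delta\Big)\dif\partial^\alpha w(y),\\
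\partial^\beta(w-A_\delta w)(x)&=(-1)^{|\beta|}\int(\partial^\beta\Phi^-_{k,\delta})(y-x)\cdot\mathrm dD^kw(y),
\end{align*}
and $\|\partial^\beta\Phi^-_{k,\delta}\|_{\lebe^1}\leq c\delta^{k-|\beta|}$ by homogeneity.

Consider a pair of points $x\in\Omega$ and $y$ that contributes to the right-hand side of \eqref{eq:leibniz}. It satisfies $d_K(x)\leq2\delta$, $y\in x-\Sigma$ and $|y-x|\leq2\delta$. In the first term $|y-x|\geq\delta$, and in the other terms $d_K(x)\geq\delta$. By \eqref{eq:cone},
$$
d_K(y)\geq\max\big\{\tfrac1{10}|y-x|,\ d_K(x)-|y-x|\big\}.
$$
In either case $y$ lies in the shell $S_\delta=\{\delta/11\leq d_K\leq4\delta\}$. By Fubini's theorem, the $\lebe^1(\Omega)$-norm of \eqref{eq:leibniz} is at most $c|D^kw|(S_\delta)$.

If $|\alpha|<k$, the same formulas give $\|\partial^\alpha R_\delta u\|_{\lebe^1(\Omega)}\leq c\delta\|u\|$. The H\"older and Sobolev inequalities give $\|\chi_\delta\partial^\alpha u\|_{\lebe^1(\Omega)}\leq c|\{d_K\leq2\delta\}|^{1/n}\|u\|$.

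Now let $\delta_i=50^{-i}\delta_0$, so that the shells $S_{\delta_i}$ are disjoint, and put
$$
R\coloneqq\frac1m\sum_{i=1}^mR_{\delta_i},\qquad\chi\coloneqq\frac1m\sum_{i=1}^m\chi_{\delta_i}.
$$
The left-hand side of \ref{it:almost} is at most $c\big(m^{-1}+\delta_0+|\{d_K\leq2\delta_0\}|^{1/n}\big)\|u\|$. Since $|K|=0$, this proves \ref{it:almost} for large $m$ and small $\delta_0$. Property \ref{it:supp} is clear. Near $K$ we have $u-Ru=\frac1m\sum_iA_{\delta_i}E_0u$, so \ref{it:comp} follows from the Arzel\`a--Ascoli theorem.
\end{proof}

The neighbourhoods of the sets $K_j$ may overlap without bound. We therefore apply the operators $R$ one after another, starting with those of high index, whose neighbourhoods can be chosen to miss the earlier sets.

\begin{proposition}\label{prop:split}
There are linear operators $B_j\colon X\to X$ such that
$$
\sum_j\|B_ju\|\leq c\|u\|\qquad\text{for }u\in X,
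$$
and such that $u\mapsto\tr_{K_j}(u-B_ju)$ is compact for every $j$.
\end{proposition}

\begin{proof}
Choose open sets $O_j\supset K_j$ with $|O_j|\leq2^{-j}$ and $O_j\cap K_i=\emptyset$ for $i<j$. Let $\chi_j$ and $R_j$ be given by Lemma~\ref{lem:localize} for $K_j$, $O_j$ and $\varepsilon=2^{-j}$. If there are only finitely many sets $K_j$, put $\chi_j=0$, $R_j=0$ and $O_j=\emptyset$ for the remaining indices. As $0\leq\chi_j\leq1$, Lemma~\ref{lem:localize}\ref{it:almost} implies
\begin{equation}\label{eq:Lproj}
\|R_ju\|+\|u-R_ju\|\leq(1+2^{1-j})\|u\| .
\end{equation}

For $0\leq j\leq m$, let $T_{j,m}=(I-R_{j+1})\cdots(I-R_m)$, with $T_{m,m}=I$. By \eqref{eq:Lproj}, $\|T_{j,m}\|\leq c$. Applying \eqref{eq:Lproj} to $T_{j,m}u$, we find
$$
\|R_jT_{j,m}u\|\leq\|T_{j,m}u\|-\|T_{j-1,m}u\|+c2^{-j}\|u\|\qquad\text{for }1\leq j\leq m .
$$
Summing over $j$ gives
\begin{equation}\label{eq:telescope}
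\sum_{j=1}^m\|R_jT_{j,m}u\|\leq c\|u\| .
\end{equation}

Repeated use of Lemma~\ref{lem:localize}\ref{it:almost} shows that $\partial^\alpha T_{j,m}u$ differs from $\prod_{j<i\leq m}(1-\chi_i)\,\partial^\alpha u$ by at most $c2^{-j}\|u\|$ in $\lebe^1(\Omega)$. Hence
$$
\|T_{j,m}u-u\|\leq c2^{-j}\|u\|+\sum_{|\alpha|\leq k}\int_{\Omega\cap\bigcup_{i>j}O_i}|\partial^\alpha u|\dif x,
$$
which tends to zero as $j\to\infty$, uniformly in $m\geq j$. For $j\leq m\leq m'$ we have $T_{j,m'}-T_{j,m}=T_{j,m}(T_{m,m'}-I)$. Therefore the limit $T_ju\coloneqq\lim_{m\to\infty}T_{j,m}u$ exists in $X$ and defines a bounded linear operator. We put $B_j\coloneqq R_jT_j$. The asserted bound follows from \eqref{eq:telescope} and Fatou's lemma.

For $i>j$, the function $R_iu$ vanishes near $K_j$, so $\tr_{K_j}R_i=0$. It follows that $\tr_{K_j}T_{j,m}=\tr_{K_j}$, and by continuity $\tr_{K_j}T_j=\tr_{K_j}$. Thus
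$$
\tr_{K_j}(I-B_j)=\tr_{K_j}(I-R_j)T_j ,
$$
and this operator is compact by Lemma~\ref{lem:localize}\ref{it:comp}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $K=K_j$, denote the sets $V_\delta^\pm$ of Section~\ref{sec:prel} by $V^\pm_{j,\delta}$. By \eqref{eq:exposed}, for small $\delta$ the compact set $K_j\cup V^+_{j,\delta}$ meets $\overline\Omega$ only in $K_j$, and it is then disjoint from all the other $K_i$. We can therefore choose $\delta_1,\delta_2,\dots$ inductively so that the sets $K_j\cup V^+_{j,\delta_j}$ are pairwise disjoint. Write $V_j^\pm=V^\pm_{j,\delta_j}$ and
$$
m_j(u)\coloneqq|D^kE_0u|(V_j^+)+|D^kE_0B_ju|(\R^n).
$$
By disjointness, the boundedness of $E_0$ and Proposition~\ref{prop:split},
\begin{equation}\label{eq:msum}
\sum_jm_j(u)\leq c\|u\| .
\end{equation}

Since $E_0u-\tilde u\in\mathcal Z$ and $[\tilde u]=0$, the jump $[E_0u]$ vanishes outside $\Gamma_0$. On $K_j$ it is the component along $\nu^{\otimes(k-1)}$ of
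$$
\tr^+_{K_j}E_0u-\tr^-_{K_j}E_0B_ju-\tr_{K_j}(u-B_ju).
$$
The last term is compact as a function of $u$. To the first two we apply \eqref{eq:traceformula} with $\delta=\delta_j$. After multiplication by the indicator of $K_j\cap\Gamma_0$, we obtain
\begin{equation}\label{eq:decomp}
\mathbf 1_{K_j}[E_0u]=\int_{V_j^+}\kappa_j^+\cdot\mathrm dD^kE_0u-\int_{V_j^-}\kappa_j^-\cdot\mathrm dD^kE_0B_ju+C_ju .
\end{equation}
Here $C_j\colon X\to\lebe^1(\Gamma_0)$ is compact, and
$$
\kappa_j^\pm(y)\coloneqq\mathbf 1_{K_j\cap\Gamma_0}\,\nu^{\otimes(k-1)}\otimes\Phi^\pm_{1,\delta_j}(y-\cdot),
$$
with the kernels that belong to the direction of $K_j$. By Proposition~\ref{prop:trace}, the components of $\kappa_j^\pm$ are continuous from $\R^n\setminus K_j$ to $\lebe^1(\Gamma_0)$ and bounded independently of $j$. In particular, \eqref{eq:decomp} implies
$$
\|C_ju\|_{\lebe^1}\leq|D^kE_0u|(K_j)+c\,m_j(u).
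$$

We lift the two integrals in \eqref{eq:decomp} componentwise by Lemma~\ref{lem:lift}\ref{it:kernel}, and $C_j$ by Lemma~\ref{lem:lift}\ref{it:compact} with $\varepsilon=2^{-j}$. This yields linear maps $\Lambda_j\colon X\to\mathcal Z$ with $[\Lambda_ju]=\mathbf 1_{K_j}[E_0u]$ and
$$
\|\Lambda_ju\|_{\bv^k}\leq c\big(|D^kE_0u|(K_j)+m_j(u)+2^{-j}\|u\|\big).
$$
By \eqref{eq:msum}, the series $\Lambda u\coloneqq\sum_j\Lambda_ju$ converges absolutely in $\mathcal Z$. It satisfies $\|\Lambda u\|_{\bv^k}\leq c\|u\|$ and \eqref{eq:goal}.

With $\mathsf S$ from Lemma~\ref{lem:smooth}, define
$$
Eu\coloneqq\mathsf S(E_0u-\Lambda u).
$$
Then $E$ is linear, $Eu=u$ in $\Omega$, and $\|Eu\|_{\bv^k}\leq c\|u\|$. The function $z=E_0u-\Lambda u-\tilde u$ belongs to $\mathcal Z$ and has $[z]=0$, so $|D^kz|(\partial\Omega)=0$ by Lemma~\ref{lem:Gamma}. Since $|\partial\Omega|=0$, the measure $D^k\tilde u$ does not charge $\partial\Omega$ either. Hence $|D^kEu|(\partial\Omega)=0$. In $\Omega$ we have $Eu=u\in\sobo^{k,1}(\Omega)$, and outside $\overline\Omega$ the function $Eu$ is smooth. So $D^kEu$ is absolutely continuous, that is, $Eu\in\sobo^{k,1}(\R^n)$.

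All constants depend only on $n$, $k$, $c_0$ and $C_\Omega$, and $c_0$ depends only on $n$, $k$ and $C_\Omega$. This gives the last assertion of the theorem.
\end{proof}

\section{Consequences and an example}\label{sec:cons}

Together with the theorem of \cite{HKT} for $1<p<\infty$, Theorem~\ref{thm:main} gives a statement for the whole range of finite exponents.

\begin{corollary}
Let $\Omega\subset\R^n$ be a domain, $k\geq1$ and $1\leq p<\infty$. The restriction map \eqref{eq:restr} is onto if and only if it has a bounded linear right inverse. In that case $\sobo^{k,p}(\Omega)$ is isomorphic to a complemented subspace of $\sobo^{k,p}(\R^n)$, and the functions vanishing in $\Omega$ form a complement.
\end{corollary}

\begin{proof}
Only the last sentence remains to be checked. The map $w\mapsto E(w|_\Omega)$ is a bounded projection with range isomorphic to $\sobo^{k,p}(\Omega)$, and its kernel consists of the functions that vanish in $\Omega$.
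\end{proof}

The same equivalence holds for functions of bounded variation of any order. For $k=1$, this shows that the domains characterized in \cite{BM} admit linear extension operators.

\begin{corollary}
Let $\Omega\subset\R^n$ be open. If every $u\in\bv^k(\Omega)$ is the restriction of a function in $\bv^k(\R^n)$, then there is a bounded linear extension operator $\bv^k(\Omega)\to\bv^k(\R^n)$.
\end{corollary}

\begin{proof}
The open mapping theorem and Lemma~\ref{lem:density} give \eqref{eq:D}. Apply the operator $\mathsf P$ of Theorem~\ref{thm:BV} to any extension of $u$.
\end{proof}

\begin{example}[Comparison with Peetre's theorem]
Let $k=1$ and $\Omega=\{x_n<0\}$. Extension by zero is a bounded linear operator into $\bv(\R^n)$, and its jump is, up to sign, the trace of $u$. By \cite{Peetre}, no bounded linear correction in $\{x_n>0\}$ that depends on this jump alone can remove it. In the notation of Lemma~\ref{lem:range}, the identity of $\lebe^1(\Gamma_0)$ has no bounded linear lifting to $\mathcal Z$. The correction $\Lambda u$ avoids this obstruction because, through \eqref{eq:traceformula}, it depends on the gradient of $u$ in the interior. Theorem~\ref{thm:main} shows that on an extension domain the interior always contains enough information for this purpose.
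\end{example}

\begin{remark}
The operator $E$ is not explicit, since its construction involves a minimax argument, a limit along an ultrafilter and a continuous selection. It also depends on $k$. We make no claim about its boundedness for other orders or exponents.
\end{remark}

\end{document}
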